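\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\AC}{\mathsf{AC^0}}
\newcommand{\Sig}[1]{\mathsf{\Sigma}_{#1}^{\mathsf{P}}}
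\newcommand{\Pii}[1]{\mathsf{\Pi}_{#1}^{\mathsf{P}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\sens}{\mathrm{sens}}
\newcommand{\forr}{\mathrm{forr}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{The Balancing Act of $\mathsf{BQP}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A randomized algorithm for $\NP$ yields randomized algorithms for the whole polynomial hierarchy. We show that, relative to oracles, quantum algorithms can stop at any level of the hierarchy. Specifically:
\begin{itemize}
\item For every $k$, there is an oracle relative to which $\Sig{k}\subseteq\BQP$ but $\Sig{k+1}\not\subseteq\BQP$. This proves a conjecture of Aaronson, Ingram, and Kretschmer. The case $k=1$ answers a 2010 question of Aaronson.
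\item More generally, for every set $F\subseteq\Nat$, there is an oracle relative to which $\Sig{k+1}\subseteq\BQP^{\Sig{k}}$ holds exactly for the $k$ outside $F$. Relative to the same oracle, $\PH$ is infinite and $\NP^{\BQP}\not\subseteq\BQP^{\PH}$.
\item There is an oracle relative to which $\Ptime=\NP$ and $\BQP=\EXP$, which proves a second conjecture of the same authors. There is also one relative to which $\BQP=\EXP$ and $\PH$ is infinite.
\end{itemize}
The proofs use two new tools. The first is a multiplicative form of the Raz--Tal Theorem, which says that even very rare $\AC$ events have nearly the same probability on Forrelated inputs as on uniform ones. The second is a decoupling lemma for $\AC$ circuits under sparse noise that is correlated with the circuit.
\end{abstract}

\tableofcontents

\section{Introduction}

Whether quantum computers can solve $\NP$-complete problems in polynomial time is one of the oldest questions about $\BQP$. Since an answer is out of reach, it is natural to ask how the question is tied to others in complexity theory. For example:
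\begin{enumerate}[(1)]
\item If $\NP\subseteq\BQP$, must $\PH\subseteq\BQP$?
\item If $\BQP$ contains the first $k$ levels of $\PH$, must it contain the next one?
\item If $\Ptime=\NP$, must $\BQP$ be smaller than $\EXP$?
\end{enumerate}
We construct oracles relative to which the answers are negative. A positive answer to any of the three would therefore need a nonrelativizing proof.

\subsection{The Contrast with \texorpdfstring{$\BPP$}{BPP}}

For $\BPP$, all three answers are positive. If $\Ptime=\NP$ then $\BPP=\Ptime\neq\EXP$, and if $\NP\subseteq\BPP$ then $\PH\subseteq\BPP$ \cite{Zac88}. The latter proof relativizes, so for every $k$ and every oracle,
\[
\Sig{k+1}\subseteq\BPP^{\Sig{k}}\quad\Longrightarrow\quad\PH\subseteq\BPP^{\Sig{k}}.
\]
Once randomness can replace one quantifier, it can replace all the later ones.

The key step is $\NP^{\BPP}\subseteq\BPP^{\NP}$, which holds because one random string can serve all nondeterministic branches. Fortnow \cite{For05} asked whether $\NP^{\BQP}\subseteq\BQP^{\NP}$, and noted that this would answer question (1) positively.

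\subsection{Relativization}

Raz and Tal \cite{RT22}, completing a program of Aaronson \cite{Aar10}, used the \textsc{Forrelation} problem to separate $\BQP$ from $\PH$ by an oracle. Aaronson, Ingram, and Kretschmer \cite{AIK22} then used \textsc{Forrelation} as a code that $\BQP$ can read and $\PH$ cannot. Their main theorem answers Fortnow's question: there is an oracle relative to which $\NP^{\BQP}\not\subseteq\BQP^{\PH}$.

That theorem rules out one proof of a positive answer to (1), but it does not give a counterexample. Its authors presented it as a step toward their Conjecture~5, which asserts that for each $k$ some oracle makes $\BQP$ contain $\Sig{k}$ but not $\Sig{k+1}$. Aaronson \cite{Aar10} had already asked for an oracle with $\NP\subseteq\BQP$ and $\PH\not\subseteq\BQP$. Toward question (3), \cite{AIK22} obtained $\Ptime=\NP\neq\BQP=\Ptime^{\#\Ptime}$ and conjectured that $\Ptime^{\#\Ptime}$ can be raised to $\EXP$.

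Later work has extended these results in several directions. Kretschmer, Qian, Sinha, and Tal \cite{KQST23} and Kretschmer, Qian, and Tal \cite{KQT25} strengthened the $\BQP^{\PH}$ lower bound to obtain quantum cryptography in worlds where $\Ptime=\NP$. Agarwal and Ben-David \cite{AB24} showed that no fixed level of the $\mathsf{QCMA}$ hierarchy contains $\PH$ relative to a random oracle. Wang \cite{Wan26} and Cakan \cite{Cak26} separated $\QMA$ from that hierarchy. Goldin, Lombardi, and Morimae \cite{GLM26} gave an oracle with $\Ptime=\NP$ and $\BQP=\mathsf{PSPACE}$. To our knowledge both conjectures have remained open, the first even for $k=1$.

\subsection{Our Results}

Our main theorem strengthens that of \cite{AIK22}. Their separation can coexist with any pattern of collapses in the chain $\BQP\subseteq\BQP^{\NP}\subseteq\BQP^{\Sig{2}}\subseteq\cdots$.

\begin{theorem}\label{thm:main}
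For every set $F\subseteq\Nat=\{0,1,2,\ldots\}$, there is an oracle relative to which all of the following hold.
\begin{enumerate}[(a)]
\item For every $k\notin F$, $\Sig{k+1}\subseteq\BQP^{\Sig{k}}$.
\item For every $k\in F$, $\Sig{k+1}\not\subseteq\BQP^{\Sig{k}}$, and even $\Pii{k+1}\not\subseteq\QMA^{\Sig{k}}$.
\item $\NP^{\BQP}\not\subseteq\BQP^{\PH}$, and even $\coNP^{\BQP}\not\subseteq\QMA^{\PH}$.
\item $\PH$ is infinite.
\end{enumerate}
\end{theorem}

Take $F=\{k,k+1,\ldots\}$. Part (a) and the identity $\BQP^{\BQP}=\BQP$ \cite{BBBV97} put $\Sig{1},\ldots,\Sig{k}$ into $\BQP$ one after another. With part (b), this proves the first conjecture.

\begin{corollary}\label{cor:conj}
For every $k$, there is an oracle relative to which $\Sig{k}\subseteq\BQP$ but $\Sig{k+1}\not\subseteq\BQP$, and even $\Pii{k+1}\not\subseteq\QMA$. In particular, there is an oracle relative to which $\NP\subseteq\BQP$ but $\PH\not\subseteq\BQP$.
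\end{corollary}

Corollary~\ref{cor:conj} is a quantum counterpart of Ko's theorem that $\PH$ can have exactly $k$ levels relative to an oracle \cite{Ko89}. Other choices of $F$ have no classical counterpart. For instance, $\BQP^{\Sig{k}}$ can contain $\Sig{k+1}$ precisely when $k$ is even.

Relative to any oracle and for $a>b$, the containment $\Sig{a}\subseteq\BQP^{\Sig{b}}$ holds if and only if $\Sig{k+1}\subseteq\BQP^{\Sig{k}}$ for all $b\le k<a$. So Theorem~\ref{thm:main} completely describes which collections of containments $\Sig{a}\subseteq\BQP^{\Sig{b}}$ an oracle can realize.

Our second theorem settles question (3), and both parts of the problem in \cite[Section 6.1]{AIK22}.

\begin{theorem}\label{thm:exp}
There is an oracle relative to which $\Ptime=\NP$ and $\BQP=\EXP$. There is also an oracle relative to which $\BQP=\EXP$ and $\PH$ is infinite.
\end{theorem}

Its closest classical relatives are Heller's oracle with $\BPP=\EXP$ \cite{Hel86} and Beigel and Maciel's oracle with $\Ptime=\NP$ and $\oplus\Ptime=\EXP$ \cite{BM99}.

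\subsection{Proof Techniques}

We sketch the ideas in the order in which they appear.

The Raz--Tal Theorem says that an $\AC$ event has the same probability under the Forrelated and uniform distributions, up to an additive error of about $1/\sqrt N$. This says nothing about events rarer than $1/\sqrt{N}$, and both of our theorems depend on such events. We prove the following for the variant of the Raz--Tal distribution due to Wu \cite{Wu20}.

\begin{theorem}[Theorem~\ref{thm:mult}, informal]
If $f$ is an $\AC$ circuit of quasipolynomial size, then the Forrelated and uniform distributions give values of $\Pr[f=1]+2^{-T}$ that agree up to a factor of $\exp\bigl(T^2\,\mathrm{polylog}(N)/\sqrt N\bigr)$.
\end{theorem}

Aaronson \cite{Aar10} proved a bound of this type for conjunctions of literals. The new ingredient is that the level-two Fourier weight of an $\AC$ function is bounded by a multiple of its mean, up to a tiny error. This turns Wu's estimate into a differential inequality for the acceptance probability.

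To prove Theorem~\ref{thm:exp}, we must encode the answers of $\EXP$ machines that can read their own encodings. We fill the encoding region with uniform bits, pick the most likely list of answers, and then switch to a random encoding of that list. The list has doubly exponentially small probability, but the switch barely changes that probability. Hence some encoding is consistent with itself.

\bigskip

For Corollary~\ref{cor:conj}, our starting point is the proposal in \cite[Section 6.2]{AIK22}. One places a hard $\Sig{k+1}$ instance in the oracle and encodes the answers to all $\Sig{k}$ questions in layers of \textsc{Forrelation} instances, where each layer answers questions about the layers below it. One then changes the hard instance from no to yes and repairs the layers. If every oracle bit changes with small probability, no quantum algorithm notices. Our hard instance is an OR of Sipser functions, and the change is to plant one accepted input at a random position.

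There are two obstacles. The first is that the layers are correlated with the hard instance. We would like to treat them as uniform, but we need a union bound over all $\Sig{k}$ questions, and there are far too many of these for the additive Raz--Tal error. We express a high moment of the change probability as the probability of a single rare $\AC$ event, and then apply the multiplicative theorem. Goldin, Lombardi, and Morimae \cite{GLM26} use a related sampling device, together with the additive theorem, to handle advice.

The second obstacle remains even when the layers are uniform. The set of repaired positions depends on the change made below, and a machine can see both. For all we know at first, the lower change could point the machine to a repaired position. Our decoupling lemma (Lemma~\ref{lem:decouple}) excludes this by superimposing many independent repairs, after which the layer no longer reveals which of them was the true one.

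\bigskip

For general $F$, we must also encode $\Sig{j+1}$ answers for $j>k$ while proving a lower bound at level $k$. These answers can change with certainty. However, their decoder has a $\Sig{j}$ oracle and can find the planted position. So we keep a separate table of answers for each possible position and repair only the relevant table. This use of a hard-to-find address is modeled on the cheat sheets of Aaronson, Ben-David, and Kothari \cite{ABK16}.

\section{Preliminaries}

\subsection{Notation and Basic Tools}

We write $[M]=\{1,\ldots,M\}$, and $\log$ is to base $2$. We identify bits with signs $\pm1$ when convenient. A function on $\{\pm1\}^N$ is identified with its multilinear extension, whose coefficients are the Fourier coefficients $\hat f(S)$. We write $\D(f)$ for decision tree depth, and $\sens(f,x)$ for the number of coordinates of $x$ whose flip changes $f(x)$.

For a random variable $Z$ and an integer $t\ge1$, let $\norm{Z}_t=(\E|Z|^t)^{1/t}$. We use Minkowski's inequality, Jensen's inequality in the form $\norm{\E[Z\mid Y]}_t\le\norm{Z}_t$, and the bound
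\begin{equation}\label{eq:max}
\Bigl\lVert\max_{i\in[R]}|Z_i|\Bigr\rVert_t\le R^{1/t}\max_{i\in[R]}\norm{Z_i}_t .
\end{equation}

\subsection{Circuit Complexity}

Let $\AC[s,d]$ be the set of functions computed by circuits with at most $s$ unbounded fan-in AND and OR gates and depth at most $d$, with negations only at the inputs. Here $s\ge2$ and $d\ge1$. The class is closed under negation and under substituting literals or constants for variables. A $p$-random restriction leaves each variable free with probability $p$ and otherwise fixes it uniformly, independently across variables.

\begin{theorem}[\cite{Ros17}; see also \cite{HMS23}]\label{thm:rossman}
There is an absolute constant $c_0\ge1$ such that, for $f\in\AC[s,d]$, a $p$-random restriction $\rho$, and every integer $j\ge0$,
\[
\Pr[\D(f_\rho)\ge j]\le\bigl(p\,(c_0\log s)^{d}\bigr)^j.
\]
\end{theorem}

Put $\lambda(s,d)=2(c_0\log s)^d$. We always take $p=1/\lambda(s,d)$, so that the bound reads $2^{-j}$. The next lemma is a moment form of the sensitivity tail bounds in \cite{GSTW16,AIK22}, and its proof follows \cite{AIK22}.

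\begin{lemma}\label{lem:sens}
If $f\in\AC[s,d]$ and $x$ is uniform, then $\norm{\sens(f,x)}_t\le2t\,\lambda(s,d)$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(s,d)$. Let $S$ contain each coordinate independently with probability $1/\lambda$, and let $\rho$ fix the other coordinates according to $x$. At most $\D(f_\rho)$ of the sensitive coordinates of $x$ lie in $S$, so $\sens(f,x)\le\lambda\E_S\D(f_\rho)$. For uniform $x$, the restriction $\rho$ is $(1/\lambda)$-random, so $\Pr[\D(f_\rho)\ge u]\le2^{-u}$ for all real $u\ge0$. Hence $\E\D(f_\rho)^t\le t!/(\ln2)^t\le(2t)^t$, and Jensen's inequality gives the result.
\end{proof}

We also need the average-case depth hierarchy theorem of H\aa stad, Rossman, Servedio, and Tan.

\begin{theorem}[{\cite[Theorem 10.1]{HRST17}, as stated in \cite[Section 2.5]{AIK22}}]\label{thm:hrst}
Fix $k\ge0$. For all large $n$ there is a function $S_{k,n}$ on $2^{\Theta(n)}$ bits (the Sipser function of depth $k+2$, or its negation) with the following properties. A $\Sig{k+1}$ machine with oracle access to the input computes $S_{k,n}$ in time $\poly(n)$. Every circuit in $\AC[2^{\poly(n)},k+1]$ agrees with $S_{k,n}$ on at most a $\frac12+O(2^{-n/4})$ fraction of inputs.
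\end{theorem}

Applying this to constant circuits shows that $S_{k,n}$ is balanced up to $O(2^{-n/4})$. Applying it to a circuit and its negation then gives the following.

\begin{corollary}\label{cor:hrst}
Circuits in $\AC[2^{\poly(n)},k+1]$ distinguish the uniform distributions on $S_{k,n}^{-1}(0)$ and $S_{k,n}^{-1}(1)$ with advantage $O(2^{-n/4})$.
\end{corollary}

\subsection{Complexity Classes and Oracles}

As usual, $\Sig{0}=\Ptime$, and all machines in a relativized tower of classes may query the oracle $\cO$. Let $K_0^{\cO}=\cO$. For $k\ge1$, let $K_k^{\cO}$ consist of the encodings of triples $\langle N,x,1^u\rangle$ such that the $\mathsf{\Sigma}_k$ alternating oracle machine $N$ accepts $x$ within $u$ steps. Encodings may be padded to any greater length. Then $K_k^{\cO}$ is complete for $\Sig{k}$ relative to $\cO$, so a $\Sig{k}$ oracle can always be taken to be $K_k^{\cO}$.

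\begin{fact}[\cite{FSS84}]\label{fact:fss}
Fix $k\ge0$. For each $w$, the bit $K_k^{\cO}(w)$ is an $\AC[2^{\poly(|w|)},k+1]$ function of the values of $\cO$ on strings of length at most $|w|$. For $k\ge1$, the output of any $\Sig{k}$ oracle machine on a fixed input of length $n$ is likewise an $\AC[2^{\poly(n)},k+1]$ function of the oracle.
\end{fact}

\subsection{Other Background}

The following is the hybrid bound of \cite{BBBV97}, in the form of \cite[Section 2.6]{AIK22}, averaged with Jensen's inequality.

\begin{lemma}\label{lem:bbbv}
Consider a quantum algorithm with a fixed initial state that makes $Q$ queries. Let $x$ be a fixed input, and let $y$ be a random input with $\Pr[y_i\ne x_i]\le p$ for every $i$. The acceptance probabilities on $x$ and $y$ differ in absolute value by at most $8Q\sqrt p$ in expectation.
\end{lemma}

For $N$ a power of $2$, let $H$ be the $N\times N$ Hadamard matrix with entries $\pm N^{-1/2}$. For $x,y\in\{\pm1\}^N$, put $\forr(x,y)=\frac1N\langle y,Hx\rangle\in[-1,1]$. There is a quantum query algorithm that runs in time $\mathrm{polylog}(N)$ and accepts $(x,y)$ with probability $(1+\forr(x,y))/2$ \cite{AA18}.

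\section{A Multiplicative Raz--Tal Theorem and Its First Consequences}

\subsection{Rare Events Under \textsc{Forrelation}}

Tal \cite{Tal17} bounded the level-two Fourier weight of $\AC$ functions. We need a bound that shrinks with the mean.

\begin{lemma}\label{lem:level2}
Let $f\in\AC[s,d]$ be $\{0,1\}$-valued, let $\lambda=\lambda(s,d)$, and let $T\ge6$ be an integer. Then
\[
\sum_{|S|=2}|\hat f(S)|\le\lambda^2T^2\bigl(\E f+2^{-T}\bigr).
\]
\end{lemma}

\begin{proof}
The indicator of a leaf at depth $j$ in a decision tree has mean $2^{-j}$ and level-two weight $\binom j2 2^{-j}$. Summing over accepting leaves gives $\sum_{|S|=2}|\hat g(S)|\le\frac12\D(g)^2\E g$ for every $\{0,1\}$-valued $g$.

Let $\rho$ be a $(1/\lambda)$-random restriction. Then $\E_\rho\widehat{f_\rho}(S)=\lambda^{-|S|}\hat f(S)$. Splitting according to whether $\D(f_\rho)\le T$ and using Theorem~\ref{thm:rossman},
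\[
\lambda^{-2}\sum_{|S|=2}|\hat f(S)|\le\frac12\E_\rho\bigl[\D(f_\rho)^2\E f_\rho\bigr]\le\frac{T^2}2\E f+\frac12\sum_{j>T}j^22^{-j}.
\]
The last sum equals $(T^2+4T+6)2^{-T}$, which is at most $2T^22^{-T}$.
\end{proof}

We use Wu's distribution \cite{Wu20}, with a slightly different constant. Let $W_u$ be a standard Brownian motion in $\mathbb R^N$, and let $B_u=(W_u,HW_u)\in\mathbb R^{2N}$. Put
\[
\theta=\frac1{8\ln(8N)},\qquad\tau=\min\bigl\{\theta,\ \inf\{u:\norm{B_u}_\infty\ge1/2\}\bigr\}.
\]
To sample from $\cF_N$, draw $B_\tau$ and round its coordinates independently to signs, preserving their means. For multilinear $f$ we then have $\E_{\cF_N}f=\E f(B_\tau)$.

\begin{theorem}\label{thm:mult}
The distribution $\cF_N$ on $\{\pm1\}^{2N}$ has the following properties.
\begin{enumerate}[(i)]
\item $\E_{\cF_N}\forr\ge\theta/2$, whereas $\forr$ has mean $0$ under the uniform distribution $\mathcal U$.
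\item For every $f\in\AC[s,d]$ and every integer $T\ge6$,
\[
\left|\ln\frac{\Pr_{\cF_N}[f=1]+2^{-T}}{\Pr_{\mathcal U}[f=1]+2^{-T}}\right|\le\frac{\lambda(s,d)^2\,T^2}{\sqrt N}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For multilinear $f(x,y)$, the second derivatives in a single variable vanish. Dynkin's formula therefore gives
\begin{equation}\label{eq:dynkin}
\E f(B_{\min(u,\tau)})=f(0)+\int_0^u\E\bigl[\mathbf 1_{r<\tau}\,\cL f(B_r)\bigr]\,dr,
\qquad\cL=\sum_{i,j}H_{ij}\,\partial_{y_i}\partial_{x_j}.
\end{equation}

Part (i) is as in \cite{Wu20}. Since $\cL\,\forr=1$, we have $\E_{\cF_N}\forr=\E\tau$. Each of the $2N$ coordinates of $B_u$ is a standard Brownian motion, so it reaches absolute value $1/2$ by time $\theta$ with probability at most $2e^{-1/(8\theta)}=1/(4N)$. Thus $\tau=\theta$ with probability at least $1/2$.

For part (ii), write $\lambda=\lambda(s,d)$ and fix $z\in[-\frac12,\frac12]^{2N}$. Following \cite{CHHL19,Wu20}, let the restriction $\pi$ independently leave each coordinate $a$ free with probability $\frac12$ and set it to $\pm1$ with probability $\frac14\pm\frac{z_a}2$. Multilinearity gives $\E_\pi f_\pi(v)=f(z+v/2)$ for all $v$. Hence
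\[
f(z)=\E_\pi\bigl[\E f_\pi\bigr]\qquad\text{and}\qquad\partial_a\partial_bf(z)=4\E_\pi\widehat{f_\pi}(\{a,b\})\quad(a\ne b).
\]
Every $f_\pi$ is in $\AC[s,d]$, so Lemma~\ref{lem:level2} yields
\[
|\cL f(z)|\le\frac4{\sqrt N}\E_\pi\sum_{|S|=2}|\widehat{f_\pi}(S)|\le\kappa\bigl(f(z)+2^{-T}\bigr),\qquad\kappa=\frac{4\lambda^2T^2}{\sqrt N}.
\]
Let $\phi(u)=\E f(B_{\min(u,\tau)})+2^{-T}$. Since $f\ge0$ on the solid cube, $\phi$ is positive. By \eqref{eq:dynkin}, $\phi$ is absolutely continuous and $|\phi'(u)|\le\kappa\,\phi(u)$ almost everywhere. Therefore $|\ln\phi(\theta)-\ln\phi(0)|\le\kappa\theta\le\kappa/4$, which is the claim.
\end{proof}

\subsection{The \textsc{Forrelation} Code}

A \emph{codeword of order $h$} is a list of $4^h$ strings in $\{\pm1\}^{2N}$, where $N=2^{h^2}$. It has $2^{h^2+2h+1}$ bits, and the corresponding $\theta$ is $\Theta(1/h^2)$. Its \emph{score} is the average of $\forr$ over the list. It \emph{encodes $0$} if the score is at most $\theta/8$, and it \emph{encodes $1$} if the score is at least $3\theta/8$. Let $\cC_0$ be the uniform distribution on codewords, and let $\cC_1$ draw the $4^h$ strings independently from $\cF_N$.

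\begin{lemma}\label{lem:code}
The following hold for codewords of order $h$.
\begin{enumerate}[(i)]
\item Both bits have encodings. Given oracle access to a codeword that encodes a bit, a quantum algorithm recovers the bit with bounded error in time $\poly(h)$.
\item A sample from $\cC_\beta$ fails to encode $\beta$ with probability at most $\exp(-\Omega(4^h/h^4))$.
\item Let $f\in\AC[s,d]$ read $R$ independent codewords, along with other bits independent of them, and let $T\ge6$ be an integer. Switching any of these codewords between $\cC_0$ and $\cC_1$ changes $\ln(\Pr[f=1]+2^{-T})$ by at most $R\,4^h\,\lambda(s,d)^2\,T^2\,2^{-h^2/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Encodings exist by Theorem~\ref{thm:mult}(i). To decode, run the quantum test on a random member of the list and repeat $O(1/\theta^2)$ times. Part (ii) is Hoeffding's inequality. For part (iii), switch one string at a time. Theorem~\ref{thm:mult}(ii) applies for every value of the remaining inputs. It amounts to two linear inequalities between probabilities, so it survives averaging over those inputs.
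\end{proof}

\subsection{Oracles Where \texorpdfstring{$\BQP=\EXP$}{BQP = EXP}}

The next lemma finds codewords that encode the outputs of circuits reading those same codewords. Put $\delta_m=2^{-4\cdot2^m}$. Call a circuit \emph{$m$-small} if it has depth at most $\log^2m$ and size at most $2^{2^{m\log m}}$.

\begin{lemma}\label{lem:fixedpoint}
Let $m$ be sufficiently large. Let $Y=(Y_w)_{w\in\{0,1\}^m}$ range over lists of codewords of order $m$, and let $Z$ be a uniform string. Let $G$ and $e_w$, for $w\in\{0,1\}^m$, be $m$-small circuits in $(Y,Z)$. Suppose that $\Pr[G=1]\ge\delta_{m-1}/3$ for uniform $Y$. Then there are bits $z_w$ and a value $y$ of $Y$ such that each $y_w$ encodes $z_w$ and
\[
\Pr_Z\bigl[G(y,Z)=1\text{ and }e_w(y,Z)=z_w\text{ for all }w\bigr]\ge\delta_m .
\]
\end{lemma}

\begin{proof}
There are $2^{2^m}$ choices of $(z_w)$. For one of them, the event ``$G=1$ and $e_w=z_w$ for all $w$'' has probability at least $\frac13 2^{-3\cdot2^m}$ for uniform $Y$. This event has a circuit with $\lambda=2^{O(m\log^3m)}$.

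Now draw each $Y_w$ from $\cC_{z_w}$ instead. Apply Lemma~\ref{lem:code}(iii) with $R=2^m$ and $T=4\cdot2^m$. The bound there is $o(1)$, so the event still has probability at least $\frac162^{-3\cdot2^m}-\delta_m\ge2\delta_m$. By Lemma~\ref{lem:code}(ii), the probability that some $Y_w$ fails to encode $z_w$ is at most $\delta_m$. So with probability at least $\delta_m$, the event holds and all the encodings are correct. Averaging over $Y$ gives the required $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $E^{\cO}$ consist of the (paddable) encodings $w$ of pairs $\langle N,x\rangle$ such that the deterministic oracle machine $N$ accepts $x$ within $2^{|w|}$ steps. This language is complete for $\EXP^{\cO}$. For $|w|=m$, the bit $E^{\cO}(w)$ is a DNF with at most $2^{2^m}$ terms in the values of $\cO$ on strings of length at most $2^m$. Since $\BQP\subseteq\EXP$ relativizes, we obtain $\BQP=\EXP$ as soon as $E^{\cO}\in\BQP^{\cO}$.

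The oracle has two parts, $\cO(0y)=A(y)$ and $\cO(1y)=C(y)$, and it is $0$ on the empty string. Fix a large constant $m_0$. For each $m\ge m_0$, \emph{level $m$} of $A$ occupies the strings of length $m^2+3m+1$ and holds one codeword of order $m$ for each $w\in\{0,1\}^m$. The rest of $A$ is $0$.

\medskip\noindent\emph{The first oracle.}
Set $C(w0^{|w|^2-|w|})=K_1^{\cO}(w)$ for nonempty $w$, and $C=0$ elsewhere. This defines $C$ from $A$ by recursion on length, and it makes $\Ptime^{\cO}=\NP^{\cO}$ for every $A$.

Each value of $\cO$ on a string of length at most $u$ is a constant, a bit of $A$, or a depth-$2$ circuit of size $2^{\poly(u)}$ in values on strings of length at most $\sqrt u$. Unrolling the recursion, as in \cite{AIK22}, one circuit of depth $O(\log\log u)$ and size $2^{\poly(u)}$ computes all these values and their negations from $A$. So for $|w|\le m$, the bit $E^{\cO}(w)$ is a circuit in $A$ of depth $O(\log m)$ and size $2^{2^{O(m)}}$.

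We fix the levels in order. After step $m$ we will have bits $z_w$ for $m_0\le|w|\le m$, each encoded by the codeword for $w$. Let $G_m$ be the event that $E^{\cO}(w)=z_w$ for all these $w$, and let $G_{m_0-1}$ be the sure event. We maintain the invariant that $\Pr[G_m]\ge\delta_m$ when the levels above $m$ are uniform.

At step $m$, apply Lemma~\ref{lem:fixedpoint} with $G=G_{m-1}$ and $e_w=E^{\cO}(w)$. Here $Y$ is level $m$, and $Z$ consists of the finitely many bits of higher levels that these circuits read. The circuits are $m$-small because $m_0$ is large. The lemma fixes level $m$ and restores the invariant.

Each $G_m$ depends only on the levels up to some $m'\ge m$. After step $m'$ it is determined, and it contains the event $G_{m'}$, which has positive probability. So $G_m$ holds for the final oracle. Thus the codeword for $w$ encodes $E^{\cO}(w)$ whenever $|w|\ge m_0$, and Lemma~\ref{lem:code}(i) gives $E^{\cO}\in\BQP^{\cO}$.

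\medskip\noindent\emph{The second oracle.}
Now let $C$ instead have a slot for an input to each function $S_{k,n}$, located on strings of length greater than $n$ and, for fixed $k$, polynomial in $n$. The language $L_k$ of strings $0^n$ whose slot $(k,n)$ is accepted by $S_{k,n}$ is in $\Sig{k+1}$ relative to $\cO$.

Enumerate the pairs $(k_i,N_i)$, where $k_i\ge1$ and $N_i$ is a $\Sig{k_i}$ oracle machine. Choose rapidly growing $m_1<m_2<\cdots$ above $m_0$, and put $n_i=2^{m_i}$. In particular, we require that $N_i(0^{n_i})$ reads only strings of length at most $n_{i+1}$, and that its circuit has depth at most $\log m_i$ and size at most $2^{2^{(m_i\log m_i)/2}}$. All of $C$ outside the slots $(k_i,n_i)$ is $0$.

Run the same construction, with one addition at the start of step $m=m_i$. The event $G_{m-1}$ does not depend on slot $(k_i,n_i)$. For every value of $A$, Theorem~\ref{thm:hrst} shows that $N_i$ errs on $0^{n_i}$ with probability at least $1/3$ when this slot is uniform. So we can fix the slot so that the event ``$G_{m-1}$ holds and $N_i$ errs on $0^{n_i}$'' has probability at least $\delta_{m-1}/3$. Use this event as $G$ in Lemma~\ref{lem:fixedpoint}, and include the error of $N_i$ in $G_m$ and in all later events. The circuits remain $m$-small, and they read only bits of $C$ that are already fixed.

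As before, every $G_m$ holds in the end. Hence $\BQP=\EXP$, and $L_k\notin\Sig{k}$ for every $k\ge1$.
\end{proof}

\section{Complete Control over \texorpdfstring{$\BQP$ and $\PH$}{BQP and PH}}

In this section we prove Theorem~\ref{thm:main}. We first prove two lemmas about $\AC$ circuits on uniform inputs, then a query complexity version of the theorem, and finally the oracle statement.

\subsection{\texorpdfstring{$\AC$}{AC0} Circuits Under Correlated Noise}

Call a random bit string $v$ \emph{$p$-sparse} if each coordinate is $1$ with probability at most $p$. The coordinates may be arbitrarily correlated. Throughout this subsection $Y$ is a uniform bit string, and the norms in the statements are over $Y$.

The first lemma extends the block sensitivity bound of \cite{AIK22} from disjoint blocks to all sparse noise. Like that bound, it is proved by introducing one new variable for each perturbation.

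\begin{lemma}\label{lem:noise}
There is a number $K=K(s,d,t)=O(t\log s)^{d+3}$, with $K\ge t$, for which the following holds. Let $f\in\AC[s,d]$ have at most $s$ inputs, let $1/s\le p\le1$, and let $v$ be $p$-sparse and independent of $Y$. Then
\[
\norm{\Pr_v[f(Y)\ne f(Y\oplus v)]}_t\le Kp .
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor1/p\rfloor$, so that $1/(2p)\le m\le s$. Draw independent copies $v_1,\ldots,v_m$ of $v$, and let $Z$ count the $j$ with $f(Y)\ne f(Y\oplus v_j)$. By Jensen's inequality, the norm in the statement is at most $\norm Z_t/m$.

Put $w=\lceil(t+1)\log s\rceil+1$. Call $(v_1,\ldots,v_m)$ \emph{crowded} if some coordinate is $1$ in at least $w$ of the strings. This has probability at most
\[
s\binom mwp^w\le\frac{s}{w!}\le s^{-t}\le m^{-t}.
\]
So crowded tuples contribute at most $1$ to $\E Z^t$.

Fix a tuple that is not crowded. For each $y$, define
\[
g_y(z)=f(y\oplus z_1v_1\oplus\cdots\oplus z_mv_m),\qquad z\in\{0,1\}^m.
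\]
Each input to $f$ depends on fewer than $w$ bits of $z$. Writing the inputs and their negations as DNFs shows that $g_y\in\AC[s',d+2]$ with $s'=s^{O(t)}$. For uniform $y$ and $z$, the string $y\oplus z_1v_1\oplus\cdots\oplus z_mv_m$ is uniform, and $\sens(g_y,z)$ is the value of $Z$ at that string. By Lemma~\ref{lem:sens}, the conditional $t$th moment of $Z$ is at most $(2t\lambda(s',d+2))^t$.

Therefore $\norm Z_t/m\le2p\,(1+2t\lambda(s',d+2))$.
\end{proof}

The second lemma allows the circuit to be random and correlated with the noise.

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $(e,v)$ be a random pair independent of $Y$, where $e\in\AC[s,d]$ is a $\{0,1\}$-valued function of at most $s$ inputs and $v$ is $p$-sparse, with $1/s\le p\le1$. Then, with $K=K(s,d,t)$,
\[
\norm{\E_{e,v}e(Y\oplus v)}_t\le\norm{\E_e e(Y)}_t+2K\sqrt p .
\]
\end{lemma}

\begin{proof}
Let $m=\lceil1/\sqrt p\rceil$. Draw independent copies $(e_1,v_1),\ldots,(e_m,v_m)$, and put $u=v_1\oplus\cdots\oplus v_m$. For every $y$,
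\begin{equation}\label{eq:decouple}
\E_{e,v}e(y\oplus v)\le\E\Bigl[\frac1m\sum_{j=1}^me_j(y\oplus u)\Bigr]+\frac1m\sum_{j=1}^m\Pr\bigl[e_j(y\oplus v_j)\ne e_j(y\oplus u)\bigr],
\end{equation}
where the expectation and probabilities on the right are over the $m$ pairs. We set $y=Y$ and bound the norms of the two terms.

For the second term, condition on $(e_j,v_j)$. The string $u\oplus v_j$ is independent of this pair, and it is $\sqrt p$-sparse because $(m-1)p\le\sqrt p$. The string $Y\oplus v_j$ is uniform. So Lemma~\ref{lem:noise} bounds the norm of the conditional probability by $K\sqrt p$. By Minkowski's inequality, the second term has norm at most $K\sqrt p$.

By Jensen's inequality, the norm of the first term is at most the norm of $\frac1m\sum_je_j(Y\oplus u)$, taken over $Y$ and the pairs together. The string $Y\oplus u$ is uniform and independent of the pairs, so this variable has the same distribution as $\frac1m\sum_je_j(Y)$.

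Put $\psi(y)=\E_ee(y)$. Given $Y=y$, the sum $\sum_je_j(y)$ is binomial with parameters $m$ and $\psi(y)$. Its $t$th moment is
\[
\sum_{j_1,\ldots,j_t\in[m]}\psi(y)^{|\{j_1,\ldots,j_t\}|}\le(m\psi(y)+t)^t,
\]
since each index either repeats one of fewer than $t$ earlier values or takes one of at most $m$ new ones. So the first term in \eqref{eq:decouple} has norm at most $\norm{\psi(Y)}_t+t/m\le\norm{\psi(Y)}_t+K\sqrt p$.
\end{proof}

\subsection{Lower Bounds for Towers of Encodings}

Fix an integer constant $c\ge2$. Throughout this subsection, $n$ tends to infinity and
\[
M=2^n,\qquad t=n^c,\qquad s=2^{t}.
\]
Implied constants may depend on $c$.

\begin{definition}\label{def:tower}
A \emph{tower} describes a string of at most $s$ bits, divided as follows.
\begin{itemize}
\item The \emph{base} consists of $M$ blocks. It comes with two distributions $\cD_0,\cD_1$ on the contents of a block.
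\item Above it are \emph{layers} $1,\ldots,L$, where $L\le c$. Each layer has an order $h$ with $n\le h\le n^c$. It consists of at most $2^{3h}$ \emph{cells}, each holding a codeword of order $h$.
\item Each cell $r$ has a \emph{label circuit} $C_r\in\AC[s,c]$, which reads only the base and the layers below $r$. It also has a \emph{trigger set} $A_r\subseteq[M]$.
\end{itemize}
\end{definition}

A tower defines a pair of random strings $(X,X')$.
\begin{itemize}
\item To sample $X$, draw the blocks independently from $\cD_0$. Then, layer by layer, draw each cell $r$ independently from $\cC_{C_r(X)}$.
\item To sample $X'$, start from $X$, choose a uniform $\alpha\in[M]$, and redraw block $\alpha$ from $\cD_1$. Then, layer by layer, redraw cell $r$ from $\cC_{C_r(X')}$ if $\alpha\in A_r$ and $C_r(X')\ne C_r(X)$. Leave the other cells alone.
\end{itemize}
For a Boolean function $g$, let
\[
\sigma_g(X)=\Pr[g(X')\ne g(X)\mid X].
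\]
We consider two conditions on a tower, for an integer $d\le c$.
\begin{enumerate}
\item[(T1)] No function in $\AC[s,d]$ distinguishes $\cD_0$ from $\cD_1$ with advantage more than $2^{-n/c}$.
\item[(T2)] Every cell $r$ has $C_r\in\AC[s,d]$ or $|A_r|\le1$.
\end{enumerate}

\begin{theorem}\label{thm:tower}
Suppose a tower satisfies (T1).
\begin{enumerate}[(i)]
\item For every $g\in\AC[s,d]$, we have $|\Pr[g(X)=1]-\Pr[g(X')=1]|=o(1)$.
\item If the tower also satisfies (T2), then for every family $\cG\subseteq\AC[s,d]$ of at most $s$ functions,
\[
\E_X\Bigl[\max_{g\in\cG}\sigma_g(X)\Bigr]\le2^{-\Omega(n)} .
\]
\end{enumerate}
\end{theorem}

Part (ii) is the main point: for most $X$, all the functions in $\cG$ are stable at once. Part (i) is essentially the hybrid argument that keeps $\PH$ infinite in \cite{AIK22}.

The proof compares the \emph{real} experiment above with an \emph{ideal} one, in which every draw from $\cC_1$ for a cell is replaced by a draw from the uniform distribution $\cC_0$. The base is sampled as before.

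The ideal experiment has a simple structure. Let $U$ and $U'$ be the parts of $X$ and $X'$ below layer $\ell$, and let $Y$ be layer $\ell$ of $X$. The set of redrawn cells in layer $\ell$ is determined by $(\alpha,U,U')$. We may therefore write layer $\ell$ of $X'$ as $Y\oplus v$, where $v$ is uniform on the redrawn cells and zero elsewhere, and
\begin{equation}\label{eq:indep}
Y\text{ is uniform and independent of }(\alpha,U,U',v).
\end{equation}

\begin{lemma}\label{lem:ideal}
Assume (T1) and (T2). In the ideal experiment, $\norm{\sigma_g(X)}_t\le2^{-\Omega(n)}$ for every $g\in\AC[s,d]$.
\end{lemma}

\begin{proof}
Let $\eps_\ell$ be the maximum of $\norm{\sigma_g(X)}_t$ over the $g\in\AC[s,d]$ that read only the base and layers $1,\ldots,\ell$. For such $g$, the value $\sigma_g(X)$ depends only on that part of $X$. We show that $\eps_\ell\le2^{-\Omega(n)}$ by induction on $\ell$.

\medskip\noindent\emph{The base.}
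Let $g$ read only the base. Define $\tilde\sigma_g$ like $\sigma_g$, but with block $\alpha$ redrawn from $\cD_0$. For fixed $X$ and $\alpha$, the event that $g$ changes is an $\AC[s,d]$ function of the new block. So (T1) gives $\sigma_g(X)\le\tilde\sigma_g(X)+2^{-n/c}$.

We bound $\tilde\sigma_g$ by the resampling argument of \cite{KQT25}. Draw two independent bases from $\cD_0^M$. For $z\in\{0,1\}^M$, let $X^z$ take block $a$ from the first base if $z_a=0$ and from the second otherwise. With both bases fixed, $g^*(z)=g(X^z)$ is in $\AC[s,d]$. For uniform $z$, the base $X^z$ and the unused blocks are independent samples from $\cD_0^M$. Hence $\E[\sens(g^*,z)\mid X^z]=M\tilde\sigma_g(X^z)$. Jensen's inequality and Lemma~\ref{lem:sens} give
\[
\eps_0\le2^{-n/c}+\frac{2t\lambda(s,d)}M=2^{-\Omega(n)}.
\]

\medskip\noindent\emph{The inductive step.}
Let $g$ read the base and layers $1,\ldots,\ell$, and use the notation of \eqref{eq:indep}. Let $p(U)$ be the maximum of $2^{-n}$ and the values $\sigma_{C_r}(U)$, over the cells $r$ of layer $\ell$ with $C_r\in\AC[s,d]$. A cell is redrawn only if its label changes and $\alpha\in A_r$. So by (T2), the string $v$ is $p(U)$-sparse given $U$. By \eqref{eq:max} and $s^{1/t}=2$,
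\begin{equation}\label{eq:p}
\norm{p(U)}_t\le2^{-n}+2\eps_{\ell-1}.
\end{equation}

Fix $U$, and define the random function $e(y)=\mathbf 1[g(U,y)\ne g(U',y)]$. It lies in $\AC[4s+3,d+2]$, and the pair $(e,v)$ is independent of $Y$. Comparing both $g(U,Y)$ and $g(U',Y\oplus v)$ with $g(U,Y\oplus v)$ gives
\[
\sigma_g(U,Y)\le\Pr_v[g(U,Y)\ne g(U,Y\oplus v)]+\E_{e,v}e(Y\oplus v).
\]
Moreover, $\E_ee(y)=\sigma_{g(\cdot,y)}(U)$. Put $K=K(4s+3,d+2,t)=\poly(n)$. Lemma~\ref{lem:noise} bounds the first term and Lemma~\ref{lem:decouple} bounds the second, so
\[
\Bigl(\E_Y\sigma_g(U,Y)^t\Bigr)^{1/t}\le\Bigl(\E_Y\sigma_{g(\cdot,Y)}(U)^t\Bigr)^{1/t}+3K\sqrt{p(U)} .
\]

Now take the $t$-norm over $U$. For each fixed $y$, the function $g(\cdot,y)$ is in $\AC[s,d]$ and reads nothing above layer $\ell-1$. Since $U$ and $Y$ are independent, the first term on the right has norm at most $\eps_{\ell-1}$. Also $\lVert\sqrt{p(U)}\rVert_t\le\norm{p(U)}_t^{1/2}$. With \eqref{eq:p}, we get
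\[
\eps_\ell\le\eps_{\ell-1}+3K\sqrt{2^{-n}+2\eps_{\ell-1}} .
\]
There are at most $c$ layers, so $\eps_L\le2^{-\Omega(n)}$.
\end{proof}

We next transfer this bound to the real experiment. Let $X^{(1)},\ldots,X^{(t)}$ be copies of $X'$ that are independent given $X$.

\begin{lemma}\label{lem:transfer}
Let $P$ be an event computed from $(X,X^{(1)},\ldots,X^{(t)})$ by a circuit of constant depth and size $2^{\poly(n)}$. Then
\[
\Pr_{\mathrm{real}}[P]+2^{-nt}=(1\pm o(1))\Bigl(\Pr_{\mathrm{ideal}}[P]+2^{-nt}\Bigr).
\]
\end{lemma}

\begin{proof}
Fix the base of $X$, the indices $\alpha_1,\ldots,\alpha_t$, and the $t$ new blocks. These have the same distribution in both experiments, so it suffices to prove the estimate for each fixed value.

Draw in advance independent codewords $Z_{r,j,\beta}\sim\cC_\beta$, for all cells $r$, all $0\le j\le t$, and $\beta\in\{0,1\}$. Layer by layer, set
\[
X_r=Z_{r,0,C_r(X)},\qquad
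X^{(j)}_r=\begin{cases}Z_{r,j,C_r(X^{(j)})}&\text{if }\alpha_j\in A_r\text{ and }C_r(X^{(j)})\ne C_r(X),\\X_r&\text{otherwise.}\end{cases}
\]
This produces the real experiment. If all the $Z_{r,j,1}$ are drawn from $\cC_0$ instead, it produces the ideal one.

Each layer of these formulas takes depth $O(c)$ and size $2^{\poly(n)}$. So $P$ is a constant-depth circuit of size $2^{\poly(n)}$ in the $Z$'s. Switch the $Z_{r,j,1}$ one layer at a time, using Lemma~\ref{lem:code}(iii) with $T=nt$. A layer of order $h\ge n$ changes $\ln(\Pr[P]+2^{-nt})$ by at most
\[
(t+1)\,2^{3h}\cdot4^h\cdot\poly(n)\cdot2^{-h^2/2}=o(1),
\]
and there are at most $c$ layers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
For (i), Lemma~\ref{lem:transfer} lets us pass to the ideal experiment at a cost of $o(1)$. By \eqref{eq:indep}, the layers of $X$ are then uniform and independent of its base, and the same is true of $X'$. For each $\alpha$, the two base distributions differ only in block $\alpha$. So (T1) bounds the difference by $2^{-n/c}$.

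For (ii), observe that in either experiment
\[
\E\sigma_g(X)^t=\Pr\bigl[g(X^{(j)})\ne g(X)\text{ for all }j\in[t]\bigr].
\]
The event on the right is covered by Lemma~\ref{lem:transfer}. With $\eps=2^{-\Omega(n)}$ the bound from Lemma~\ref{lem:ideal}, the real moment is at most $2(\eps^t+2^{-nt})$. So $\norm{\sigma_g(X)}_t\le2(\eps+2^{-n})$ in the real experiment. By \eqref{eq:max},
\[
\E\max_{g\in\cG}\sigma_g(X)\le s^{1/t}\cdot2(\eps+2^{-n})=2^{-\Omega(n)}.\qedhere
\]
\end{proof}

\subsection{The Oracle}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We describe the layout of $\cO$, state an invariant that implies part (a), and then diagonalize while preserving the invariant.

\medskip\noindent\emph{Layout.}
Let $h_0=10$ and $h_{\ell+1}=h_\ell^3$. \emph{Region $\ell$} consists of the strings whose length is in $(h_\ell,h_{\ell+1}]$. Strings of length at most $h_0$ get the value $0$. Using a fixed polynomial-time addressing scheme, region $\ell$ has room for three things.
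\begin{itemize}
\item A \emph{header} of $h_\ell$ bits. It is either empty or a pair $(\kappa,b)$ with $\kappa\in\Nat\cup\{\infty\}$ and $b\le\ell$. The pair announces that region $b$ holds a base of \emph{type} $\kappa$.
\item A \emph{base} of $2^{h_\ell}$ blocks, each of at most $2^{2h_\ell^2}$ bits.
\item A \emph{cell} $(j,w,a)$ for each $0\le j\le\ell$, $w\in\{0,1\}^{h_\ell}$, and $0\le a\le2^{h_\ell}$. Each cell holds a codeword of order $h_\ell$, and there are at most $2^{3h_\ell}$ cells.
\end{itemize}
Bits that we do not specify are $0$. Note that for $|w|=h_\ell$, the bit $K_{j+1}^{\cO}(w)$ does not depend on region $\ell$ or any later region.

Consider a base in region $b$, and put $n=h_b$. If its type $\kappa$ is finite, each block holds an input to $S_{\kappa,n}$, and the block is \emph{positive} if $S_{\kappa,n}$ accepts it. If $\kappa=\infty$, each block holds a codeword of order $n$ that encodes a bit, and the block is positive if that bit is $1$. Define
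\[
L_\kappa=\{0^{h_b}:\text{region }b\text{ has header }(\kappa,b)\text{ and its base has a positive block}\}.
\]
Relative to $\cO$, we have $L_\kappa\in\Sig{\kappa+1}$ for finite $\kappa$ by Theorem~\ref{thm:hrst}, and $L_\infty\in\NP^{\BQP}$ by Lemma~\ref{lem:code}(i).

If region $\ell$ has a header $(\kappa,b)$ with $\kappa<j$, and the base in region $b$ has a positive block, let $\key_j(\ell)\in[2^{h_b}]$ be the index of the first such block. In all other cases let $\key_j(\ell)=0$.

\medskip\noindent\emph{The invariant.}
We build $\cO$ in stages $i=0,1,2,\ldots$. Each stage fixes a finite, nonempty run of consecutive regions, starting with the first region not yet fixed. We ensure the following.
\begin{quote}
$(\ast)$ If region $\ell$ is fixed in stage $i$, then for all $j\le i$ with $j\notin F$ and all $w\in\{0,1\}^{h_\ell}$, the cell $(j,w,\key_j(\ell))$ encodes $K_{j+1}^{\cO}(w)$.
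\end{quote}
These cells exist because $\ell\ge i$.

The invariant implies part (a). Fix $j\notin F$. All but finitely many regions are fixed in stage $j$ or later. Given an instance of $K_{j+1}^{\cO}$, pad it to a string $w$ of length $h_\ell$, where $\ell$ is the first such region for which this is possible. The length grows at most polynomially. Read the header of region $\ell$. If it is $(\kappa,b)$ with $\kappa<j$, the question of whether one of the first $u$ blocks in region $b$ is positive is in $\Sig{\kappa+1}\subseteq\Sig{j}$. So binary search with a $\Sig{j}$ oracle finds $\key_j(\ell)$. Finally, decode the cell $(j,w,\key_j(\ell))$ using Lemma~\ref{lem:code}(i). This is a $\BQP^{\Sig{j}}$ algorithm.

\medskip\noindent\emph{The requirements.}
Enumerate the following requirements, one per stage. Here $V$ ranges over polynomial-time quantum oracle verifiers, and $N$ over $\Sig{k}$ oracle machines.
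\begin{enumerate}
\item[(R1)] For $k\in F$: with oracle $K_k^{\cO}$, $V$ is not a $\QMA$ verifier for the complement of $L_k$.
\item[(R2)] For $k\in\Nat$: with oracle $K_k^{\cO}$, $V$ is not a $\QMA$ verifier for the complement of $L_\infty$.
\item[(R3)] For $k\ge1$: with oracle $\cO$, $N$ does not decide $L_k$.
\end{enumerate}
These give the $\QMA$ statements in (b) and (c), and part (d). The $\BQP$ statements follow because $\BQP^{\Sig{k}}$ is closed under complement and contained in $\QMA^{\Sig{k}}$.

\medskip\noindent\emph{Stage $i$.}
Choose a constant $L\ge1$ such that, on input $0^n$, the machine in the current requirement runs in time at most $n^{3^L}$ for all large $n$. Choose a large index $b$, and put $n=h_b$ and $M=2^n$. Fix the remaining regions before $b$ in order. Give each an empty header, and put an encoding of $K_{j+1}^{\cO}(w)$ into every cell $(j,w,a)$. They then satisfy $(\ast)$.

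The machine's behavior on $0^n$ depends only on regions up to $b+L-1$. Give regions $b,\ldots,b+L-1$ the header $(\kappa,b)$, where $\kappa$ is listed in the table below. We fill these regions using a tower.
\begin{itemize}
\item Its base is the base of region $b$. For finite $\kappa$, the distribution $\cD_\beta$ is uniform on $S_{\kappa,n}^{-1}(\beta)$. For $\kappa=\infty$, it is $\cC_\beta$ conditioned on encoding $\beta$.
\item Its $L$ layers consist of the cells $(j,w,a)$ of these regions with $j\le i$ and $j\notin F$.
\item The label circuit of $(j,w,a)$ is the circuit of depth $j+2$ for $K_{j+1}^{\cO}(w)$ from Fact~\ref{fact:fss}, with all bits outside the tower hard-wired.
\end{itemize}
The remaining parameters are as follows.
\[
\begin{array}{c|c|c|l}
\text{requirement}&\kappa&d&\text{trigger set of the cell }(j,w,a)\\\hline
\text{(R1)}&k&k+1&[M]\text{ if }j<k,\quad\{a\}\cap[M]\text{ if }j>k\\
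\text{(R2)}&\infty&\max(k+1,\,i+2)&[M]\\
\text{(R3)}&k&k+1&[M]
\end{array}
\]
In (R1) the case $j=k$ does not occur, since $k\in F$ and $j\notin F$.

This is a tower in the sense of Definition~\ref{def:tower} for a constant $c\ge5$ that depends on the stage but not on $b$. We take $c$ large enough that $s$ also bounds the size and number of the circuits used below, and then take $b$ large.

Condition (T1) holds by Corollary~\ref{cor:hrst} when $\kappa$ is finite, and by parts (ii) and (iii) of Lemma~\ref{lem:code} when $\kappa=\infty$. Condition (T2) holds for (R2), since every label circuit has depth at most $i+2$. It holds for (R1), since cells with $j<k$ have label circuits of depth $j+2\le k+1$, and the other cells have trigger sets of size at most $1$.

Call a value of $X$ or $X'$ \emph{legal} if writing it into the oracle makes $(\ast)$ true for regions $b,\ldots,b+L-1$.

\begin{claim}\label{claim:legal}
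With probability $1-o(1)$, both $X$ and $X'$ are legal.
\end{claim}

\begin{proof}[Proof of Claim]
At most $2s$ codewords are drawn for cells, each of order at least $n$. By Lemma~\ref{lem:code}(ii), with probability $1-o(1)$ every one of them encodes the label for which it was drawn. Suppose this happens.

Then every cell $r$ of $X$ encodes $C_r(X)$, so $X$ is legal. In $X'$, every cell $r$ with $\alpha\in A_r$ encodes $C_r(X')$, because it was either redrawn for that label or its label did not change. This covers all cells except those with $j>k$ in (R1). For such $j$, the key in $X'$ is $\alpha$, since block $\alpha$ is the only positive block. The cell $(j,w,\alpha)$ has trigger set $\{\alpha\}$, so it is covered too.
\end{proof}

Observe that $0^n\notin L_\kappa$ for every value of $X$, and $0^n\in L_\kappa$ for every value of $X'$. It remains to choose a legal value that defeats the machine.

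\medskip\noindent\emph{Requirements (R1) and (R2).}
Let $\cG$ consist of the circuits for the bits of $K_k^{\cO}$ that $V$ can query on input $0^n$. By Fact~\ref{fact:fss}, these have depth at most $k+1\le d$. By Theorem~\ref{thm:tower}(ii), Claim~\ref{claim:legal}, and Markov's inequality, there is a legal value $x$ of $X$ such that
\[
\max_{g\in\cG}\sigma_g(x)\le2^{-\Omega(n)}\qquad\text{and}\qquad\Pr[X'\text{ is legal}\mid X=x]\ge\tfrac12 .
\]
If, under $x$, no witness makes $V$ accept $0^n$ with probability at least $2/3$, then write $x$ into the oracle. This violates completeness.

Otherwise fix such a witness. Given $X=x$, each bit that $V$ can query changes with probability at most $2^{-\Omega(n)}$. By Lemma~\ref{lem:bbbv}, passing to $X'$ changes the acceptance probability by $o(1)$ in expectation. So there is a legal value $x'$ of $X'$ under which $V$ accepts the same witness with probability more than $1/3$. Write $x'$ into the oracle. This violates soundness.

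\medskip\noindent\emph{Requirement (R3).}
By Fact~\ref{fact:fss}, the output of $N$ on $0^n$ is in $\AC[s,d]$. By Theorem~\ref{thm:tower}(i), $N$ accepts under $X$ and under $X'$ with probabilities that differ by $o(1)$. It should reject under $X$ and accept under $X'$, so under one of them it errs with probability at least $\frac12-o(1)$. By Claim~\ref{claim:legal}, it errs on some legal value. Write that value into the oracle.

\medskip
Later stages change neither the regions that the machine depends on nor the membership of $0^n$ in $L_\kappa$. So the final oracle satisfies $(\ast)$ and every requirement.
\end{proof}

\section{Open Problems}

\subsection{Encodings over a Random Oracle}
The oracle proposed in \cite[Section 6.2]{AIK22} encodes $\Sig{k}$ answers on top of a uniformly random oracle. Ours uses a planted base and diagonalization. We have not shown that their distribution satisfies Corollary~\ref{cor:conj} with probability $1$. Can the base case of Lemma~\ref{lem:ideal} be carried out for the uniform distribution, using the random projections of \cite{HRST17}?

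\subsection{Quantum Advice}
Our hard languages are unary, so they are trivial with advice. Is there an oracle relative to which $\NP\subseteq\BQP$ but $\PH\not\subseteq\mathsf{BQP/qpoly}$?

\subsection{Finite Hierarchies}
Theorem~\ref{thm:main} keeps $\PH$ infinite. Given $m$ and $F\subseteq\{0,\ldots,m-1\}$, can one realize the pattern $F$ while $\PH$ collapses to exactly its $m$th level? Our method would seem to need an analogue of Theorem~\ref{thm:mult} for a code that $\Sig{m}$ can read but $\Sig{m-1}$ cannot.

\end{document}
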